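\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\ex}{\mathbf{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Par}{\mathcal{P}}
\newcommand{\Ron}{\mathcal{R}}
\newcommand{\lap}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ro}{\varrho}
\newcommand{\tp}{^{\mathsf{T}}}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\erfc}{erfc}

\title{Spectral properties of the Fox--Li operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
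\subjclass[2020]{47B35, 45C05, 47A75, 78A60}

\begin{document}

\begin{abstract}
The Fox--Li operator of laser theory is the non-normal integral operator on $(-1,1)$ with kernel $\sqrt{\omega/(\pi i)}\,e^{i\omega(x-y)^2}$. We describe its spectrum as $\omega\to\infty$ by gluing explicit generalized eigenfunctions of a half-line problem. The outermost eigenvalues are shown to be simple, and a two-term formula for them is obtained. This settles the status of Vainshtein's formula of 1963: its second coefficient is correct only on average, and it has to be supplemented by an explicit non-constant almost periodic function of $\sqrt\omega$. The corresponding eigenfunctions are close to sines. Next, the limiting distribution of the eigenvalues at distance $O(\omega^{-1/2})$ from the unit circle is found, and it is proved to give no mass to any spiral curve. Finally, for $0<\ro<1$ the number of eigenvalues of modulus at least $\ro$ is shown to be $O(\omega^{2/3})$, and the exponent $\frac23$ is optimal.
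\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $\omega>0$, and let $\F_\omega$ be the operator on $L^2(-1,1)$ given by
\[
 \F_\omega f(x)=e^{-i\pi/4}\sqrt{\frac{\omega}{\pi}}\int_{-1}^1 e^{i\omega(x-y)^2}f(y)\,dy .
\]
Fox and Li~\cite{FL} introduced it to describe one passage of light between two plane strip mirrors. Here $\omega/\pi$ is the Fresnel number, the eigenfunctions are the modes of the resonator, and a mode with eigenvalue $\lambda$ loses the fraction $1-|\lambda|^2$ of its energy in each passage. Our aim is to locate the eigenvalues for large $\omega$. The operator is compact and far from normal, and its computed spectrum resembles a spiral which starts near $1$ and winds towards $0$, see~\cite{BIN,CH,TE}. On physical grounds, Vainshtein~\cite{V} derived an approximation which, expanded to two terms, reads
\begin{equation}\label{eq:vain}
 \log\lambda_n\approx-\frac{i\pi^2n^2}{16\omega}-(1-i)\,\frac{\pi^2n^2}{16\omega^{3/2}}\,\beta,
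 \qquad \beta=-\frac{\zeta(\frac12)}{\sqrt{2\pi}}=0.5825\ldots
\end{equation}

Little has been proved about these eigenvalues beyond their existence~\cite{NM}. Landau~\cite{La} showed that the points of the unit circle are approximate eigenvalues. About $4\omega/\pi$ singular values are close to $1$, see~\cite{BBIN}, and the leading term of the trace of each power of $\F_\omega$ was found in~\cite{BGHI}. The survey~\cite{BGI} lists the main open problems: to find the moduli of the outermost eigenvalues, to decide whether the eigenvalues cluster along a spiral and whether this spiral is Vainshtein's, to find their density, and to describe the eigenfunctions. As far as we know, even the order of the distance from the spectrum to the unit circle has not been established.

We use the idea by which Kulczycki, Kwa\'snicki, Ma{\l}ecki and St\'os~\cite{KKMS} found the eigenvalues of the Cauchy process in an interval; see~\cite{K12,Zh} for its development for the fractional Laplacian. One solves the problem on a half-line explicitly, obtaining a wave with a phase shift plus a remainder, and then glues two such solutions, one for each endpoint. Two things change in our setting. First, the remainder does not decay, and it reaches the opposite endpoint. Second, an approximate eigenfunction of a non-normal operator says nothing about its spectrum. We therefore glue infinitely many half-line solutions at once, which can be done exactly. The trace estimate that counts the eigenvalues in~\cite{KKMS} is replaced by a determinant identity of Basor and Chen~\cite{BC}.

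This is carried out in the first part of the article (Sections~\ref{sec:hl}--\ref{sec:int}), where $\F_\omega$ is viewed as the Gaussian convolution on an interval of complex length. The half-line problem is then that of the Gaussian random walk, whose Wiener--Hopf factor and its relation to $\zeta(\frac12)$ are classical~\cite{CP,Si}. Reflection of a single wave at an edge is also the basis of Vainshtein's argument, and coupling of several waves has been used formally in optics, see e.g.~\cite{CF}.

The second part (Sections~\ref{sec:eigv} and~\ref{sec:eigf}) concerns the outermost eigenvalues. For $1\le n\le c\sqrt\omega$ we prove that $\lambda_n$ is simple and
\begin{equation}\label{eq:main}
 \log\lambda_n=-\frac{i\pi^2n^2}{16\omega}-(1-i)\,\frac{\pi^2n^2}{16\omega^{3/2}}\bigl(\beta-Q(w)\bigr)+O\Bigl(\frac{n^3}{\omega^2}\Bigr),
\end{equation}
where $Q$ is the explicit power series~\eqref{eq:Q} in the variables
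\begin{equation}\label{eq:w}
 w_j=(-1)^n\exp\bigl(i\sqrt{32\pi j\omega+\pi^2n^2}\bigr),\qquad j\ge1 ;
\end{equation}
see Theorem~\ref{th:eigv}. In particular, $\omega^{3/2}(1-|\lambda_1|)$ stays between two positive constants but has no limit, and~\eqref{eq:vain} gives its mean value (Corollary~\ref{cor:radius}). Since $|Q|<0.12$, formula~\eqref{eq:vain} remains a fair approximation. The eigenfunctions are estimated in Theorem~\ref{th:eigf}.

In the third part (Sections~\ref{sec:R}--\ref{sec:count}) we count eigenvalues. Theorem~\ref{th:dist} gives their limiting distribution at distance $O(\omega^{-1/2})$ from the unit circle, which is the scale of the gaps between the turns of the spiral~\eqref{eq:vain}. On this scale no spiral curve attracts a positive proportion of them (Corollary~\ref{cor:spiral}). Let $N_\omega(\ro)$ be the number of eigenvalues with $|\lambda|\ge\ro$, where $0<\ro<1$. The singular values give $N_\omega(\ro)=O(\omega)$, and~\eqref{eq:vain}, taken literally for all $n$, would give the order $\omega^{3/4}$. In Theorem~\ref{th:count} we show that
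\[
 N_\omega(\ro)=O(\omega^{2/3}),\qquad \limsup_{\omega\to\infty}\frac{\log N_\omega(\ro)}{\log\omega}=\frac23 .
\]
We do not obtain an asymptotic formula for $N_\omega(\ro)$ with $\ro$ fixed.

\section{Notation and preliminaries}\label{sec:pre}

\noindent
Throughout, $\eta=e^{-i\pi/4}$, $L=\sqrt{8\omega}$ and $\eps\in\{1,-1\}$. Eigenvalues are counted with algebraic multiplicity, and $c$, $C$ are positive constants which may change from line to line. For $\real p>0$ let $e_p(x)=e^{-px}$, $x>0$, and let $e_p\otimes e_p$ be the operator on $L^2(0,\infty)$ with kernel $e^{-p(x+y)}$; its trace norm is $(2\real p)^{-1}$. We write $\lap u(p)=\int_0^\infty u(x)e^{-px}dx$, and $X\tp$ is the transpose of $X$, without conjugation.

Let $g(x)=(2\pi)^{-1/2}e^{-x^2/2}$. For $s\in\C$ and $f\in L^2(0,1)$ put
\[
 T_sf(x)=s\int_0^1g(s(x-y))f(y)\,dy,\qquad D(s,\lambda)=\det(I-\lambda^{-1}T_s).
\]
The kernel is entire, so $T_s$ is of trace class and $D$ is entire in $s$ and $1/\lambda$. For $s>0$ this is the convolution with $g$ on $(0,s)$, rescaled. For $s=\eta L$ it is $\F_\omega$, transplanted to $(0,1)$. All eigenvalues of $\F_\omega$ satisfy $|\lambda|<1$, since $\F_\omega$ is a compression of a unitary operator on $L^2(\R)$ which maps compactly supported functions to entire ones.

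The spectral parameter is written in the forms
\[
 \lambda=e^{\kappa^2/2}=e^{-2\pi iz}=e^{-2\pi i\theta-t/L},\qquad z=\frac{i\kappa^2}{4\pi}=\theta-\frac{it}{2\pi L},
\]
with $\theta,t$ real and $\kappa$ in $\Par=\{\real\kappa\ge0,\ |\theta|<1\}$ or in a small neighbourhood of $\Par$. The solutions of $e^{p^2/2}=\lambda$ are $\pm\kappa_j$, $j\in\Z$, where $\kappa_0=\kappa$, and $\kappa_j=\sqrt{\kappa^2-4\pi ij}$ is the principal root for $j\ne0$. For $j\ne0$, locally uniformly in $\kappa$, we have $\real\kappa_j\ge c\sqrt{|j|}$ and $\real\kappa_j=\sqrt{2\pi|j|}+O(|j|^{-1/2})$. Let
\[
 \xi_j=\kappa_j/\eta,\qquad k_j=\sqrt{4\pi|\theta+j|},\qquad E_j=e^{-\kappa_js},\qquad E_j^{1/2}=e^{-\kappa_js/2},
\]
so that $\xi_j^2=4\pi(z+j)$. Suppose that $s=\eta L$ and $\kappa\in\Par$. Then $E_j=e^{iL\xi_j}$ and $\real\xi_j\imag\xi_j=-t/L$. Moreover, $\real\xi_j\ge k_j$ if $\theta+j>0$, and $\imag\xi_j\ge k_j$ if $\theta+j<0$. Hence
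\begin{equation}\label{eq:E}
 |E_j|\le e^{\max(t,0)/k_j}\quad(\theta+j>0),\qquad |E_j|\le e^{-Lk_j}\quad(\theta+j<0).
\end{equation}
Also, uniformly for $\theta+j\ge c$ and $|t|\le C$,
\begin{equation}\label{eq:E2}
 -\kappa_js=iLk_j+t/k_j+O(1/L).
\end{equation}

We need two facts about Cauchy matrices. If $\theta\ge0$, then
\begin{equation}\label{eq:schur}
 \biggl\|\Bigl(\frac1{\sqrt{k_jk_l}\,(k_j+k_l)}\Bigr)_{j,l\ge1}\biggr\|\le\frac12 .
\end{equation}
This is Schur's test with the vector $(1/k_l)$, because
\[
 \sum_{l\ge1}\frac{k_l^{-3/2}}{k_j+k_l}\le\int_0^\infty\frac{k^{-3/2}}{k_j+k}\,\frac{k\,dk}{2\pi}=\frac1{2\sqrt{k_j}} .
\]
Next, for a finite set $S\subseteq\Z$ and $\real\kappa>0$, Cauchy's formula states that
\begin{equation}\label{eq:cauchy}
 \det\Bigl(\frac1{\kappa_j+\kappa_l}\Bigr)_{j,l\in S}=\prod_{j\in S}\frac1{2\kappa_j}\prod_{j,l\in S,\ j<l}q_{jl},\qquad q_{jl}=\Bigl(\frac{\kappa_j-\kappa_l}{\kappa_j+\kappa_l}\Bigr)^2 .
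\end{equation}
If $0<\theta<1$, $z$ is bounded and $0\le j<l$, then, using $l!\ge(l/e)^l$ for the product,
\begin{equation}\label{eq:q}
 |q_{jl}|=\frac{(4\pi)^2(l-j)^2}{|\xi_j+\xi_l|^4}\le1,\qquad \prod_{0\le j<l}|q_{jl}|\ge e^{-Cl}.
\end{equation}

Let $X$ be a bounded operator on $\ell^2(\Z)$ or $\ell^2(\{0,1,\ldots\})$, and let $M\ge0$. Split $X$ into blocks, the label $0$ standing for the indices $0,\ldots,M$ and the label $1$ for all other indices. If $\|X_{11}\|<1$, we define
\[
 \Delta_M(X)=\det\bigl(I-X_{00}-X_{01}(I-X_{11})^{-1}X_{10}\bigr).
\]
This number is invariant under diagonal similarities, and it vanishes exactly when $I-X$ has a kernel. The inverse of the matrix under the determinant is a block of $(I-X)^{-1}$, so that
\begin{equation}\label{eq:lower}
 |\Delta_M(X)|\ge(1-\|X\|)^{M+1}\qquad\text{if }\|X\|<1 .
\end{equation}

Finally, we state the continuous Borodin--Okounkov identity of~\cite{BC} for even kernels. Let $k$ be an even Schwartz function such that $\sigma(p)=1-\int_\R k(x)e^{-px}dx$ has no zeros on $i\R$. Define $\ell_0$, $\Phi$ and $h$ by the following relations on $i\R$:
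\[
 \log\sigma(p)=\int_\R\ell_0(x)e^{-px}dx,\qquad\Phi=e^{\lap\ell_0},\qquad\frac{\Phi(-p)}{\Phi(p)}-1=\int_\R h(x)e^{-px}dx .
\]
For $s>0$, let $k_s$ be the operator with kernel $k(x-y)$ on $L^2(0,s)$, and let $H$ have the kernel $h(s+x+y)$ on $L^2(0,\infty)$. Then
\begin{equation}\label{eq:BC}
 \det(I-k_s)=\exp\Bigl(s\ell_0(0)+\int_0^\infty x\,\ell_0(x)^2dx\Bigr)\det(I-H^2).
\end{equation}

\section{Spectral problem in the half-line}\label{sec:hl}

\noindent
We take $k=g/\lambda$, so that $\sigma(p)=1-e^{(p^2-\kappa^2)/2}$. In order to control $\Phi$ up to the line $\real\kappa=0$, we factor out the zeros $\pm\kappa$. The even function $\sigma(p)(1-p^2)/(\kappa^2-p^2)$ has no zeros in a strip around $i\R$, and it equals $1+O(|p|^{-2})$ there. Its logarithm is therefore $\int_\R\ell(x)e^{-px}dx$, where $\ell$ is even, continuous, exponentially decaying, and holomorphic in $z$ for $|\theta|<1$. If $\real\kappa>0$, Frullani's integral gives
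\begin{equation}\label{eq:Phi}
 \ell_0(x)=\ell(x)+\frac{e^{-|x|}-e^{-\kappa|x|}}{|x|},\qquad\Phi(p)=\frac{p+\kappa}{p+1}\,e^{\lap\ell(p)} .
\end{equation}
In this case $\Phi$ and $1/\Phi$ are bounded in the right half-plane, and $\Phi(p)\Phi(-p)=\sigma(p)$ on $i\R$. The second formula in~\eqref{eq:Phi} continues $\Phi$ to $\kappa$ in a neighbourhood of $\Par$.

In the rest of this section $\real\kappa>0$ and $0<\delta<\min_j\real\kappa_j$. The function $\mu=1/\sigma-1$ has Gaussian decay on vertical lines, and its residue at $\kappa_j$ is $-1/\kappa_j$. For large $R_0$, the interval $[R_0,R_0+1]$ contains $O(R_0)$ of the numbers $\real\kappa_j$, and hence it contains a point $R$ at distance at least $c/R_0$ from all of them. On the line $\real p=R$ we have $|p^2-\kappa_j^2|\ge c$ for all $j$, and so
\begin{equation}\label{eq:line}
 |\mu(R+iv)|\le C\min\bigl(1,e^{(R^2-v^2)/2}\bigr),\qquad v\in\R,
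\end{equation}
with $C$ locally uniform in $\Par$. Let $\Psi$ be bounded and holomorphic for $\real p\ge\delta$. Moving the contour to such lines, we obtain
\begin{equation}\label{eq:res}
 \frac1{2\pi i}\int_{\real p=\delta}\Psi(p)\mu(p)e^{-px}dp=\sum_{j\in\Z}\frac{\Psi(\kappa_j)}{\kappa_j}\,e^{-\kappa_jx}
\end{equation}
for $x>0$, and then by analyticity for $|\arg x|<\frac\pi4$. For $u\in L^2(0,\infty)$, let $Uu(x)$ be the left-hand side of~\eqref{eq:res} with $\Psi=\Phi\,\lap u$. This is an entire function, and in every horizontal strip
\begin{equation}\label{eq:U}
 |Uu(x)|\le C\|u\|_2\,e^{-\delta\real x}.
\end{equation}

\begin{theorem}\label{th:hl}
Let $\real\kappa>0$ and $l\in\Z$. The entire function $\psi_l(x)=e^{\kappa_lx}-\Phi(\kappa_l)\,Ue_{\kappa_l}(x)$ satisfies
\[
 \int_0^\infty g(x-y)\psi_l(y)\,dy=\lambda\psi_l(x),\qquad x\in\C .
\]
For $|\arg x|<\frac\pi4$ it is given by
\begin{equation}\label{eq:psi}
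 \psi_l(x)=e^{\kappa_lx}-\sum_{j\in\Z}\frac{\Phi(\kappa_j)\Phi(\kappa_l)}{\kappa_j(\kappa_j+\kappa_l)}\,e^{-\kappa_jx}.
\end{equation}
\end{theorem}

\begin{proof}
Write $q=\kappa_l$, and define $V\in L^2(\R)$ by
\[
 \int_\R V(x)e^{-px}dx=\frac{\Phi(q)}{\Phi(p)(q-p)},\qquad p\in i\R .
\]
We apply the Paley--Wiener theorem three times. The right-hand side differs from $1/(q-p)$ by a function in the Hardy space $H^2$ of the right half-plane, so $V(x)=e^{qx}$ for $x<0$. The transform of $\lambda V-g*V$ is $\lambda\Phi(q)\Phi(-p)/(q-p)$, which is in $H^2$ of the left half-plane, so $g*V=\lambda V$ on $(0,\infty)$. In the inversion formula for $V$, replace $p$ by $-p$ and use $1/\Phi(-p)=\Phi(p)+\Phi(p)\mu(p)$. The first summand contributes nothing for $x>0$, so $V=\Phi(q)Ue_q$ there.

Thus $e^{qx}-V(x)$ equals $0$ for $x<0$ and $\psi_l(x)$ for $x>0$. Since convolution with $g$ multiplies $e^{qx}$ by $\lambda$, the equation holds for $x>0$, and hence for all $x$. Formula~\eqref{eq:psi} is a case of~\eqref{eq:res}.
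\end{proof}

\begin{remark}
The term $j=0$ of $\psi_0$ is the reflected wave, and the remaining terms play the role of the remainder in~\cite{KKMS}. When $|\lambda|=1$, the terms with $j\ge1$ oscillate without decay along the ray $\arg x=-\frac\pi4$. This is the origin of $Q$ in~\eqref{eq:main}.
\end{remark}

\section{Properties of the reflection coefficients}\label{sec:refl}

\noindent
We symmetrize the coefficients in~\eqref{eq:psi} by setting
\[
 \gamma_j=\frac{\Phi(\kappa_j)}{\sqrt{\kappa_j}},\qquad A_{jl}=\frac{\gamma_j\gamma_l}{\kappa_j+\kappa_l},\qquad\nu(\kappa)=A_{00}=\frac{2e^{2\lap\ell(\kappa)}}{(1+\kappa)^2}.
\]
By~\eqref{eq:Phi} and~\eqref{eq:schur}, the matrix $(A_{jl})_{j,l\ne0}$ is a bounded operator, holomorphic in $\kappa$ near $\Par$. The function $\nu$ is also holomorphic there, and $\gamma_0^2=2\kappa\nu(\kappa)$. Since $e^{2\lap\ell(0)}=(1-e^{-\kappa^2/2})/\kappa^2$, we have $\nu(0)=1$.

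For $|\lambda|>1$, expansion of $\log\sigma$ gives $\ell_0(x)=-\sum_{n\ge1}\lambda^{-n}n^{-3/2}g(x/\sqrt n)$. Integrating term by term and using $e^{\kappa_j^2/2}=\lambda$, we find that
\begin{equation}\label{eq:chi}
 \Phi(\kappa_j)^2=\chi(\kappa_j),\qquad\chi(p)=\exp\Bigl(-\sum_{n\ge1}\frac1n\erfc\bigl(p\sqrt{n/2}\bigr)\Bigr).
\end{equation}
In the sector $|\arg p|\le\frac\pi4$, $p\ne0$, we have $|\erfc p|\le C/|p|$. Hence $\chi$ is continuous and non-zero there, it tends to $1$ at infinity, and~\eqref{eq:chi} extends to $|\lambda|=1$, $\kappa_j\ne0$. Furthermore,
\begin{equation}\label{eq:dchi}
 (\log\chi)'(p)=\sqrt{\frac2\pi}\sum_{n\ge1}\frac{e^{-np^2/2}}{\sqrt n}.
\end{equation}
By~\cite[25.12.12]{DLMF}, this equals $2/p-2\beta+O(p^2)$ as $p\to0$. Since $\nu(\kappa)=\chi(\kappa)/(2\kappa^2)$ for $\kappa>0$, we recover the known expansion~\cite{CP,Si}
\begin{equation}\label{eq:nu}
 \log\nu(\kappa)=-2\beta\kappa+O(\kappa^3).
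\end{equation}

Let $r(u)=|\chi(\eta\sqrt{4\pi u})|$ for $u>0$. In Appendix~\ref{app:r} we prove that
\begin{equation}\label{eq:r}
 r(j)\le1\ \ (j=1,2,\ldots),\qquad r(u)\le\tfrac32\ \ (u\ge1),\qquad r(u)\le8\pi u\,e^{-2.9\sqrt u}\ \ (u\le1).
\end{equation}
For $0<\theta<1$ and $t\in\R$ define the matrix $B(\theta,t)$ by
\begin{equation}\label{eq:B}
 B_{jl}(\theta,t)=\frac{b_jb_l}{k_j+k_l},\qquad b_j=\Bigl(\frac{r(\theta+j)}{k_j}\,e^{t/k_j}\Bigr)^{1/2},\qquad j,l\ge0 .
\end{equation}
It is the Gram matrix of the functions $b_je_{k_j}$. It is bounded by~\eqref{eq:schur}, and it is norm continuous in $(\theta,t)$, because a small change of the parameters multiplies its positive entries by factors uniformly close to $1$. For $t=0$ we have $B_{jl}=|A_{jl}|$.

\begin{lemma}\label{lem:B}
For $0<\theta<1$ we have $\|(B_{jl}(\theta,0))_{j,l\ge1}\|\le\frac34$ and $\|B(\theta,0)\|<1$.
\end{lemma}

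\begin{proof}
The first bound follows from~\eqref{eq:schur} and~\eqref{eq:r}. Next, $B_{00}=r(\theta)/(8\pi\theta)\le e^{-2.9\sqrt\theta}$, and
\[
 \sum_{l\ge1}B_{0l}^2\le2k_0B_{00}\sum_{l\ge1}\frac{3}{2k_l^3}\le\frac{3\zeta(\frac32)}{4\pi}\sqrt\theta\,B_{00}\le\frac58\sqrt\theta\,B_{00}.
\]
The Schur complement of the block $j,l\ge1$ in $I-B$ is therefore at least $1-e^{-2.9\sqrt\theta}(1+2.5\sqrt\theta)$, which is positive. Hence $I-B$ is positive and invertible. Since $B\ge0$, the lemma follows.
\end{proof}

\section{Spectral problem in the interval}\label{sec:int}

\noindent
Let $-\frac\pi4\le\arg s\le0$ and $\real\kappa>0$. Such an $s$ is a non-negative combination of $\eta$ and $1$, so the sequence $(E_j)$ is bounded by~\eqref{eq:E}. By~\eqref{eq:schur}, the functions $|\kappa_j|^{-1/2}e_{\kappa_j}$ have a bounded Gram matrix. Consequently, the formulas
\[
 (Ju)_j=\gamma_jE_j^{1/2}\lap u(\kappa_j),\qquad K=JJ\tp=\bigl(E_j^{1/2}A_{jl}E_l^{1/2}\bigr)_{j,l\in\Z}
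\]
define bounded operators $J:L^2(0,\infty)\to\ell^2(\Z)$ and $K:\ell^2(\Z)\to\ell^2(\Z)$. The matrix $K$ tells us when half-line solutions can be glued.

\begin{proposition}\label{prop:glue}
Suppose that $a\in\ell^2(\Z)$ and $a=\eps Ka$. Define $\alpha_j$ by $a_j=\sqrt{\kappa_j}\,E_j^{1/2}\alpha_j$. Then $F(x)=\sum_j\alpha_je^{-\kappa_jx}$ extends from $|\arg x|<\frac\pi4$ to an entire function, and
\[
 f(x)=F(sx)-\eps F(s-sx)
\]
satisfies $T_sf=\lambda f$.
\end{proposition}

\begin{proof}
Let $u=\eps J\tp a=\eps\sum_lE_l\alpha_l\Phi(\kappa_l)e_{\kappa_l}$. Then $Ju=a$, that is, $\alpha_j=\Phi(\kappa_j)\lap u(\kappa_j)/\kappa_j$. Hence $F=Uu$ and $(\sqrt{\kappa_j}\,\alpha_j)\in\ell^2$. The series for $u$ and the series $F(s+\cdot)=\sum_lE_l\alpha_le_{\kappa_l}$ both converge in $L^2(0,\infty)$. With $V_l=\Phi(\kappa_l)Ue_{\kappa_l}$, Theorem~\ref{th:hl} reads
\[
 \int_0^\infty g(x-y)V_l(y)\,dy-\lambda V_l(x)=-\int_0^\infty g(x+y)e^{-\kappa_ly}dy .
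\]
Multiply by $\eps E_l\alpha_l$ and sum, using~\eqref{eq:U}. This gives
\[
 \int_0^\infty g(x-y)F(y)\,dy-\lambda F(x)=-\eps G(x),\qquad G(x)=\int_0^\infty g(x+y)F(s+y)\,dy .
\]
Now deform $[0,\infty)$ into the segment $[0,s]$ followed by $s+[0,\infty)$. We obtain
\[
 \int_0^sg(x-y)F(y)\,dy-\lambda F(x)=-\eps G(x)-G(s-x).
\]
The reflection $x\mapsto s-x$ commutes with the operator on the left and multiplies the right-hand side by $\eps$. Hence this operator annihilates $F(x)-\eps F(s-x)$.
\end{proof}

We now show that the condition $a=\pm Ka$ accounts for all eigenvalues. On $i\R$ we have $\Phi(p)/\Phi(-p)-1=(\Phi^2-1)+\Phi^2\mu$, and $\Phi^2-1$ does not contribute to $h(x)$ for $x>0$. The operator $H$ of~\eqref{eq:BC} is therefore
\begin{equation}\label{eq:H}
 H=\sum_{\real\kappa_j<R}\gamma_j^2E_j\,e_{\kappa_j}\otimes e_{\kappa_j}+\frac1{2\pi i}\int_{\real p=R}\Phi(p)^2\mu(p)e^{-ps}\,e_p\otimes e_p\,dp .
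\end{equation}
This holds first for $R=\delta$, when the sum is empty, and then for every $R>0$ different from all $\real\kappa_j$. The integral converges in trace norm for all $s\in\C$, and so~\eqref{eq:BC} extends to all $s$. By~\eqref{eq:Phi},
\[
 \int_0^\infty x\,\ell_0^2\,dx=\log\frac{(1+\kappa)^2}{4\kappa}+\int_0^\infty\bigl(x\ell^2+2\ell\,(e^{-x}-e^{-\kappa x})\bigr)dx .
\]
It follows that
\begin{equation}\label{eq:D}
 \kappa D(s,\lambda)=Z(\kappa)\,e^{s(\ell(0)+\kappa-1)}\det(I-H)\det(I+H),
\end{equation}
where $Z$ is holomorphic and non-zero in a neighbourhood of $\Par$.

For $-\frac\pi4\le\arg s\le0$, formula~\eqref{eq:res} shows that $H=J\tp J$. Let $J_0$ consist of the rows $0,\ldots,M$ of $J$, let $J_1$ consist of the other rows, and put $H_1=J_1\tp J_1$. If $\|K_{11}\|<1$, then $I-\eps H_1$ has the inverse $I+\eps J_1\tp(I-\eps K_{11})^{-1}J_1$, and
\[
 \frac{\det(I-\eps H)}{\det(I-\eps H_1)}=\det\bigl(I-\eps J_0(I-\eps H_1)^{-1}J_0\tp\bigr)=\Delta_M(\eps K).
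\]
By~\eqref{eq:H} with $R$ large, $H_1$ continues holomorphically in trace norm across $\real\kappa=0$. The function $\Delta_M(\eps K)$ continues as well, since it involves $\gamma_0$ only through $\nu$ and $\gamma_0^2=2\kappa\nu$. This proves the following result.

\begin{theorem}\label{th:det}
Let $-\frac\pi4\le\arg s\le0$ and $M\ge0$. Near every point of $\Par$ at which $\|K_{11}\|<1$, the functions $\Delta_M(\pm K)$ are holomorphic in $\kappa$, and
\[
 \kappa D(s,e^{\kappa^2/2})\qquad\text{and}\qquad\Delta_M(K)\Delta_M(-K)
\]
have the same zeros, with the same multiplicities.
\end{theorem}

From now until the middle of Section~\ref{sec:count} we take $s=\eta L$ with $L$ large. By~\eqref{eq:E}, \eqref{eq:E2} and~\eqref{eq:chi}, locally uniformly in $(\theta,t)\in(0,1)\times\R$,
\begin{equation}\label{eq:KB}
 \eps K=W^{1/2}B(\theta,t)W^{1/2}+O(1/L)
\end{equation}
in operator norm. Here $B$ is extended by zero to negative indices, and $W$ is diagonal, with entries $u_j(\theta)e^{iLk_j}$ for $j\ge0$. The factors $u_j=\eps\eta^{-1}\gamma_j^2/|\gamma_j|^2$, evaluated at $t=0$, are continuous, unimodular and independent of $L$.

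\section{The outermost eigenvalues}\label{sec:eigv}

\noindent
Let $p_j=\eta\sqrt{4\pi j}$ and $c_j=\chi(p_j)/p_j$ for $j\ge1$. These are the values of $\kappa_j$ and $\gamma_j^2$ at $\kappa=0$. For $|w_j|\le1$ define
\begin{equation}\label{eq:Q}
 Q(w)=\sum_{m\ge1}\ \sum_{j_1,\ldots,j_m\ge1}\frac{c_{j_1}w_{j_1}\cdots c_{j_m}w_{j_m}}{p_{j_1}(p_{j_1}+p_{j_2})\cdots(p_{j_{m-1}}+p_{j_m})\,p_{j_m}} .
\end{equation}
In other words, $Q(w)=v\tp(I-WA^+)^{-1}Wv$, where $W=\operatorname{diag}(w_j)$, and $A^+=(A_{jl})_{j,l\ge1}$ and $v_j=\gamma_j/\kappa_j$ are taken at $\kappa=0$. By~\eqref{eq:schur} and~\eqref{eq:r}, the matrix $(|A^+_{jl}|)$ has norm at most $\frac12$. Hence~\eqref{eq:Q} converges absolutely, $Q$ is Lipschitz in the supremum norm, and
\begin{equation}\label{eq:Qbound}
 |Q(w)|\le2\|v\|^2\le2\zeta(\tfrac32)(4\pi)^{-3/2}<0.12 .
\end{equation}

\begin{theorem}\label{th:eigv}
There are $c_1,c_2>0$ such that for all large $\omega$ the operator $\F_\omega$ has distinct, algebraically simple eigenvalues $\lambda_n$, $1\le n\le c_1L$, which satisfy~\eqref{eq:main}--\eqref{eq:w} uniformly in $n$. Every other eigenvalue satisfies $|\lambda|\le e^{-c_2/L}$.
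\end{theorem}

\begin{proof}
Take $M=0$ and $\Omega=\{\kappa\in\C:|\kappa|<\delta,\ t<1\}$, with $\delta$ small. In $\Omega$ we have $k_j>3$ for $j\ne0$, so by~\eqref{eq:E},
\begin{equation}\label{eq:K11}
 \|K_{11}\|\le e^{1/3}(\tfrac12+C\delta)+Ce^{-L}\le\tfrac34 .
\end{equation}
Let $\tilde v_j=E_j^{1/2}\gamma_j/(\kappa+\kappa_j)$ for $j\ne0$. Since $\gamma_0^2=2\kappa\nu$,
\[
 \Delta_0(\eps K)=1-\eps e^{-\kappa s}\nu(\kappa)\bigl(1+2\kappa Q_\eps(\kappa)\bigr),\qquad Q_\eps=\eps\tilde v\tp(I-\eps K_{11})^{-1}\tilde v .
\]
The function $Q_\eps$ is bounded in $\Omega$, uniformly in $L$. After decreasing $\delta$ we may write, by~\eqref{eq:nu},
\[
 \nu(\kappa)(1+2\kappa Q_\eps)=e^{-2\kappa\beta_\eps(\kappa)},\qquad\beta_\eps=\beta-Q_\eps+O(|\kappa|),
\]
where $\beta_\eps$ is holomorphic and $|\beta_\eps|\le C_0$ in $\Omega$. The zeros of $\Delta_0(\eps K)$ in $\Omega$ are thus the solutions of
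\begin{equation}\label{eq:quant}
 \kappa\bigl(s+2\beta_\eps(\kappa)\bigr)=-i\pi n,\qquad n\in\Z,\quad(-1)^n=\eps .
\end{equation}

For $n=0$ we get $\kappa=0$, and $\lambda=1$ is not an eigenvalue. For $n\ne0$, a solution satisfies $|\kappa-\eta\pi n/L|\le2C_0|\kappa|/L$, so it lies in the open disc with centre $\eta\pi n/L$ and radius $4C_0\pi|n|/L^2$. For $n<0$ this disc does not meet $\Par$. If $c_1$ is small, the discs with $1\le n\le c_1L$ are contained in $\Omega$, because $t=O(n^2/L^2)$ in them, and each of them is disjoint from all the other discs. By Rouch\'e's theorem, each contains exactly one solution of~\eqref{eq:quant}, and this solution is simple. Theorem~\ref{th:det} yields simple eigenvalues $\lambda_n=e^{\kappa^2/2}$. It also shows that they include all eigenvalues with $t<1$ and $|\theta|\le c$, for a small $c$ depending on $c_1$. For $c\le\theta\le1-c$ and $0\le t\le c_2$, with $c_2$ small, Lemma~\ref{lem:B} and~\eqref{eq:KB} give $\|K\|<1$, so there are no eigenvalues in that range.

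At the $n$-th solution we have $\kappa^2=-i\pi^2n^2/L^2+O(n^2/L^3)$. Hence $\eps E_j=w_j+O(n^2/L^2)$ uniformly in $j\ge1$, with $w_j$ as in~\eqref{eq:w}. The indices $j<0$ contribute $O(e^{-L})$ to $Q_\eps$. The matrix $(A_{jl})_{j,l\ge1}$ and the vector $(\gamma_j/(\kappa+\kappa_j))_{j\ge1}$ differ in norm from $A^+$ and $v$ by $O(|\kappa|)$. Therefore $\beta_\eps=\beta-Q(w)+O(n/L)$, and
\[
 \log\lambda_n=-\frac{\pi^2n^2}{2(s+2\beta_\eps)^2}=-\frac{\pi^2n^2}{2s^2}+\frac{2\pi^2n^2}{s^3}\bigl(\beta-Q(w)\bigr)+O\Bigl(\frac{n^3}{L^4}\Bigr).
\]
Since $s^2=-8i\omega$ and $2/s^3=-(1-i)/(16\omega^{3/2})$, this is~\eqref{eq:main}.
\end{proof}

\begin{corollary}\label{cor:radius}
For large $\omega$ we have $|\lambda_1|>|\lambda_2|>|\lambda|$ for every other eigenvalue $\lambda$. For fixed $n$,
\[
 1-|\lambda_n|=\frac{\pi^2n^2}{16\omega^{3/2}}\bigl(\beta-P_n(\sqrt\omega)\bigr)+O(\omega^{-2}),
\]
where $P_n(\tau)=\real((1-i)Q(w))$ with $w_j=(-1)^ne^{i\tau\sqrt{32\pi j}}$. The function $P_n$ is almost periodic, has mean zero, and is not constant. In particular, $\omega^{3/2}(1-|\lambda_n|)$ has no limit.
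\end{corollary}

\begin{proof}
If $c_1$ is small, then by~\eqref{eq:main} and~\eqref{eq:Qbound} the numbers $-16\pi^{-2}\omega^{3/2}\log|\lambda_n|$ lie in $[0.4\,n^2,0.8\,n^2]$. This gives the ordering. The formula follows from~\eqref{eq:main} and the Lipschitz property of $Q$. The substitution turns~\eqref{eq:Q} into an absolutely convergent trigonometric series in $\tau$ with positive frequencies. The lowest frequency $\sqrt{32\pi}$ comes from the single term $\chi(p_1)w_1/p_1^3$, which is not zero. Hence $P_n$ has mean zero and a non-zero Fourier coefficient. A non-constant almost periodic function has no limit at infinity.
\end{proof}

\section{Estimates of eigenfunctions}\label{sec:eigf}

\noindent
Let $\kappa$ be the $n$-th solution of~\eqref{eq:quant}, $1\le n\le c_1L$. Put $a_0=\sqrt\kappa\,E_0^{1/2}$ and $(a_j)_{j\ne0}=\eps(I-\eps K_{11})^{-1}K_{10}a_0$. Then $a=\eps Ka$, and in Proposition~\ref{prop:glue} we have $\alpha_0=1$. Here $|E_0|\le C$ by~\eqref{eq:quant}, and the vector $(A_{j0})_{j\ne0}$ has norm $O(|\kappa|^{1/2})$. Hence $(a_j)_{j\ne0}$ has norm $O(|\kappa|)$. From $\sqrt{\kappa_j}\,\alpha_j=\eps\sum_lA_{jl}E_l^{1/2}a_l$ we get
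\[
 \sum_{j\ne0}k_j|\alpha_j|^2\le C|\kappa|^2\le Cn^2/L^2 .
\]

We claim that for arbitrary coefficients $\alpha_j$,
\begin{equation}\label{eq:bessel}
 \int_0^1\Bigl|\sum_{j\ne0}\alpha_je^{-\kappa_jsx}\Bigr|^2dx\le C\sum_{j\ne0}k_j|\alpha_j|^2 .
\end{equation}
For negative indices, the entries of the Gram matrix are at most $1/(k_j+k_l)$ in modulus by~\eqref{eq:E}, and~\eqref{eq:schur} applies. For positive indices, majorize the integral by $e\int_\R|\cdots|^2e^{-x^2}dx$. By~\eqref{eq:E2}, the Gram matrix for this weight has entries of modulus at most $Ce^{-c(k_j-k_l)^2}$, and the sum of these over $l$ is at most $Ck_j$. This proves~\eqref{eq:bessel}.

Applying~\eqref{eq:bessel} to $\alpha_j(1-e^{-\kappa_jy})$ and letting $y\searrow0$, we see that the series for $F(sx)$ represents this function in $L^2(0,1)$. By~\eqref{eq:quant}, $e^{-\kappa sx}=e^{i\pi nx}+O(n/L)$. Therefore $f(x)=2i\sin(\pi nx)+O(n/L)$ in $L^2(0,1)$, and $f\ne0$ if $c_1$ is small. Also, $f(1-x)=-\eps f(x)$. Returning to $(-1,1)$, we arrive at the following statement.

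\begin{theorem}\label{th:eigf}
If $c_1$ is small enough, then for $1\le n\le c_1L$ the eigenfunction $\ph_n$ corresponding to $\lambda_n$ is even for odd $n$ and odd for even $n$. It can be normalized so that
\[
 \bigl\|\ph_n-\sin\bigl(\tfrac{n\pi}2(1+x)\bigr)\bigr\|_2\le\frac{Cn}{\sqrt\omega}.
\]
\end{theorem}

\section{Properties of the function $\Ron$}\label{sec:R}

\noindent
Away from $\lambda=1$, the phases in~\eqref{eq:KB} behave like independent random variables. We describe the zeros through the mean of a logarithm, as in the theory of analytic almost periodic functions of Jessen and Tornehave~\cite{JT}. In this section $W=\operatorname{diag}(w_0,w_1,\ldots)$, where the $w_j$ are independent and uniformly distributed on the unit circle. A subscript $N$ on a matrix denotes its truncation to the indices $0,\ldots,N$. Define
\begin{equation}\label{eq:Ron}
 \Ron(\theta,t)=\lim_{N\to\infty}\ex\log\bigl|\det(I-W_NB_N(\theta,t))\bigr| .
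\end{equation}

\begin{lemma}\label{lem:R}
Let $0<\theta<1$. The limit~\eqref{eq:Ron} exists, and it equals $\ex\log|\Delta_M(WB(\theta,t))|$ whenever $e^{t/k_j}\le\frac65$ for all $j>M$. The function $\Ron(\theta,\cdot)$ is convex and continuously differentiable.
\end{lemma}

\begin{proof}
We treat a more general function. Let $h$ belong to the Banach space of real sequences tending to $0$, and let $B^h=(e^{(h_j+h_l)/2}B_{jl}(\theta,0))$. Then $B(\theta,t)$ corresponds to $h_j=t/k_j$. The function $\N_N(h)=\ex\log|\det(I-W_NB^h_N)|$ is the mean over a torus of the logarithm of the modulus of a polynomial in the variables $e^{h_j}w_j$. Hence it is convex in $h$, non-negative, and non-decreasing in $N$.

Choose $M$ so that $e^{h_j}\le\frac65$ for $j>M$. By Lemma~\ref{lem:B}, $\|B^h_{11}\|\le0.9$. By the Neumann series, $\Delta(w)=\Delta_M(WB^h)$ is continuous on the product of closed unit discs, and holomorphic in any finite group of variables up to the boundary. For $N>M$,
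\[
 \det(I-W_NB_N^h)=\Delta(w_0,\ldots,w_N,0,0,\ldots)\,\det\bigl(I-(W_NB^h_N)_{11}\bigr).
\]
The last factor has no zeros in the closed polydisc and equals $1$ at the origin, so it does not contribute to $\N_N$. Subharmonicity in a common factor of $w_{N+1},w_{N+2},\ldots$ gives $\N_N(h)\le\ex\log|\Delta|$, and Fatou's lemma gives $\lim\N_N(h)\le\ex\log|\Delta|$ as well. For the reverse inequality, note that $\Delta$ is a polynomial in $w_0,\ldots,w_M$, of degree at most one in each variable, with bounded coefficients and constant term $1$. On such a compact family of non-zero polynomials the functions $\log|\Delta|$ are bounded in $L^2$ of the torus. (Restrict to the circles $\{e^{i\phi}w\}$ and factor the resulting polynomials of one variable.) Thus $\log|\Delta(w_0,\ldots,w_N,0,\ldots)|$ is uniformly integrable, and
\[
 \N(h):=\lim_{N\to\infty}\N_N(h)=\ex\log|\Delta| .
\]
The function $\N$ is convex and locally bounded, and hence continuous.

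The directions in which a continuous convex function has a two-sided derivative at a given point form a closed subspace. It is therefore enough to differentiate in one coordinate $h_j$. Take $M\ge j$ and write $\Delta=P+P'w_j$, where $P$ and $P'$ do not depend on $w_j$. When $h_j$ is increased by $\tau$, Jensen's formula shows that $\N$ becomes $\ex\log\max(|P|,e^\tau|P'|)$. It remains to prove that the event $\{|P|=|P'|\}$ has probability zero.

The function $|P|^2-|P'|^2$ is real-analytic in $(w_0,\ldots,w_N)$ on the torus. Up to a null set, our event is thus independent of these variables, for every $N$. By the zero-one law and continuity, either it is null, or $|P|=|P'|$ on the whole torus. Suppose the latter. Choose a point at which $P\ne0$, and set $w_j=-P/P'$. The kernel of $W^{-1}-B^h$ is then spanned by one vector $a$, since changing $w_j$ removes the kernel.

Let $N$ be large. By continuity, $P$ and $P'$ do not vanish when $w_N$ alone varies over the closed disc. Their ratio is unimodular on the circle, and so it does not depend on $w_N$. Hence, after replacing $w_N$ by another unimodular $w_N'$, there is still a kernel vector $a'\ne0$. Since $B^h$ is symmetric, $(1/w_N-1/w_N')a_Na_N'=0$. If $a_N'=0$, then $a'$ lies in the original kernel and is a multiple of $a$. So $a_N=0$ in either case, and then also $(B^ha)_N=0$. Thus $a$ is finitely supported, and the rational function $k\mapsto\sum_le^{h_l/2}b_la_l/(k+k_l)$, with $b_l$ taken at $t=0$, vanishes at $k_N$ for all large $N$. This forces $a=0$, a contradiction.
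\end{proof}

\begin{lemma}\label{lem:R2}
We have $\Ron(\theta,t)>0$ if and only if $\|B(\theta,t)\|>1$. For large $t$, uniformly in $\theta$,
\[
 ct^{4/3}\le\Ron(\theta,t)\le Ct^{4/3}+t/k_0 .
\]
\end{lemma}

\begin{proof}
Averaging over a common phase of the $w_j$ shows that the mean in~\eqref{eq:Ron} equals $\ex\sum_i\log_+|\tau_i|$, where $\tau_i$ are the eigenvalues of $W_NB_N$. This vanishes if $\|B\|\le1$. Otherwise some $B_N$ has an eigenvalue greater than $1$, and the sum is positive for $W_N$ near $I$.

By subharmonicity, setting $w_0=0$ does not increase the mean. Since $\sum\log_+|\tau_i|$ is at least the logarithm of the modulus of the determinant,~\eqref{eq:cauchy} and~\eqref{eq:q} give
\[
 \Ron(\theta,t)\ge\log\det(B_{jl}(\theta,t))_{1\le j,l\le N}\ge ct\sqrt N-CN^2 .
\]
Take for $N$ the integer part of a small multiple of $t^{2/3}$.

By Weyl's inequality, $\Ron\le\sum_n\log_+s_n(B)$, where $s_n$ are the singular values. These coincide with the singular values of $\sum_jb_j^2\,e_{k_j}\otimes e_{k_j}$. By Lemma~\ref{lem:B}, the part of this sum with $j>4t^2$ has norm less than $1$. Therefore $\Ron\le\sum_n\log(1+s_n(X))$, where $X$ is the part with $j\le4t^2$. The term $j=0$ has norm at most $e^{t/k_0}$, and the upper bound follows from~\eqref{eq:SS} and Lemma~\ref{lem:sv} in Appendix~\ref{app:sv}.
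\end{proof}

\section{Distribution of eigenvalues near the unit circle}\label{sec:dist}

\noindent
Write the non-zero eigenvalues of $\F_\omega$ as $\lambda=\exp(-2\pi i\theta_\lambda-t_\lambda/L)$, with $0\le\theta_\lambda<1$ and $t_\lambda>0$.

\begin{theorem}\label{th:dist}
For $0\le a<b\le1$ and $T>0$,
\[
 \lim_{\omega\to\infty}\frac{\#\{\lambda:a\le\theta_\lambda<b,\ t_\lambda\le T\}}{\sqrt{8\omega}}=2\int_a^b\partial_t\Ron(\theta,T)\,d\theta .
\]
For $a=0$ and $b=1$, this limit $n(T)$ satisfies $cT^{1/3}\le n(T)\le CT^{1/3}$ when $T$ is large.
\end{theorem}

\begin{proof}
Let $f\in C_c^\infty((0,1)\times\R)$, fix a large $M$, and put $v_\eps=\log|\Delta_M(\eps K)|$. The counting measure of the zeros of a holomorphic function is $\frac1{2\pi}$ times the Laplacian of the logarithm of its modulus. By Theorem~\ref{th:det},
\begin{equation}\label{eq:lap}
 \frac1L\sum_\lambda f(\theta_\lambda,t_\lambda)=\iint(v_1+v_{-1})\Bigl(\partial_t^2f+\frac{\partial_\theta^2f}{4\pi^2L^2}\Bigr)d\theta\,dt .
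\end{equation}
We show that $v_\eps\to\Ron$ weakly on compact sets.

A non-trivial finite sum $\sum n_jk_j(\theta)$ with integer $n_j$ is a non-constant real-analytic function of $\theta$, since the $k_j$ have distinct branch points. By the Riemann--Lebesgue lemma and Weyl's criterion, the joint distribution of $\theta$ and the phases $u_j(\theta)e^{iLk_j}$, $j\ge0$, tends to the product of the Lebesgue measure and the uniform measure on the infinite torus. By~\eqref{eq:KB}, for every $m>0$ the function $\max(v_\eps,-m)$ converges weakly to $\ex\max(\log|\Delta_M(WB)|,-m)$. The latter decreases to $\Ron$ as $m\to\infty$.

To remove the truncation, consider discs in the $z$-plane with real centre $\theta$ and radius $C/L$. In such a disc $\Delta_M(\eps K)$ is bounded. At the centre it is bounded away from zero, by Lemma~\ref{lem:B}, \eqref{eq:KB} and~\eqref{eq:lower}. By Jensen's formula and Harnack's inequality, the mean of $v_\eps^2$ over the concentric disc of half the radius is bounded. Integrating over the centres, we see that $v_\eps$ is bounded in $L^2_{\mathrm{loc}}(d\theta\,dt)$. The truncation therefore changes the integrals by $O(1/m)$, uniformly in $L$.

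Hence~\eqref{eq:lap} tends to $2\iint\Ron\,\partial_t^2f$. By Lemma~\ref{lem:R}, the limit measure $2\partial_t^2\Ron$ gives no mass to horizontal or vertical lines, and by Lemmas~\ref{lem:B} and~\ref{lem:R2}, $\Ron=0$ for $t\le0$. This proves the formula for $0<a<b<1$.

For the remaining cases it suffices to show that, for small $\delta$, there are at most $C(L\sqrt\delta+\sqrt L)$ eigenvalues with $|\theta|\le\delta$ and $t\le T$. Given a bound on $t$, choose $M$ so that $\|K_{11}\|\le\frac34$ for small $\kappa$, as in~\eqref{eq:K11}. Then $|\Delta_M(\eps K)|\le C(1+|E_0|)$. If $t=-1$ and $\kappa\in\Par$ is small, then $|E_0|=e^{-1/\real\xi_0}\le e^{-1/|\kappa|}$. Hence $\|K\|\le\frac45$ by~\eqref{eq:K11}, and $|\Delta_M(\eps K)|\ge c$ by~\eqref{eq:lower}.

In the variable $2\pi Lz$, cover the region in question by discs of radius $T+2$ with centres $n+i$, $n\in\Z$, $|n|\le2\pi L\delta+1$. If $|n|\ge4T+8$, then in the doubled disc $\log|E_0|\le C\sqrt{L/|n|}$ by~\eqref{eq:E}. By Jensen's formula the disc contains at most $C\sqrt{L/|n|}$ zeros, and these bounds add up to $O(L\sqrt\delta+\sqrt L)$. The other discs lie in $\{|\kappa|\le C_1/\sqrt L\}$. For $|\kappa|\le4C_1/\sqrt L$ we have $\log|E_0|\le C\sqrt L$. Jensen's formula in the variable $\kappa$, centred at $\sqrt{2/L}$, shows that they contain $O(\sqrt L)$ zeros.

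Finally, $n$ is non-decreasing, and $\int_0^Tn=2\int_0^1\Ron(\theta,T)\,d\theta$ is comparable to $T^{4/3}$ by Lemma~\ref{lem:R2}. The bounds for $n(T)$ follow.
\end{proof}

In these coordinates, the turns of the spiral~\eqref{eq:vain} tend to the lines $t=4\sqrt2\pi\beta(\theta+j)$, $j\ge0$. However, $\partial_t\Ron(\theta,\cdot)$ is continuous for every $\theta$, so by Fubini's theorem the limit measure gives no mass to the graph of any continuous function. Thus the turns have a thickness of the same order as their spacing, in the following sense.

\begin{corollary}\label{cor:spiral}
Let $\tau$ be a continuous function on $[0,1]$, and let $\delta_\omega\to0$. Then the number of eigenvalues with $|t_\lambda-\tau(\theta_\lambda)|\le\delta_\omega$ is $o(\sqrt\omega)$.
\end{corollary}

\section{The number of eigenvalues outside a disc}\label{sec:count}

\begin{theorem}\label{th:count}
Let $0<\ro<1$. As $\omega\to\infty$, we have $N_\omega(\ro)=O(\omega^{2/3})$ and $N_\omega(\ro)/\sqrt\omega\to\infty$. The estimate $N_\omega(\ro)=O(\omega^a)$ is false for every $a<\frac23$.
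\end{theorem}

The second assertion follows from Theorem~\ref{th:dist}, since $n(T)\to\infty$. For the other two we use Jensen's formula,
\[
 \J_\ro(s):=\sum_\lambda\log_+\frac{|\lambda|}\ro=\int_{-1/2}^{1/2}\log|D(s,\ro e^{-2\pi i\theta})|\,d\theta ,
\]
where the sum runs over the eigenvalues of $T_s$.

\subsection{Upper bound}

Let $s=\eta L$, $|\lambda|=\ro$ and $0<|\theta|\le\frac12$. By~\eqref{eq:D}, $\log|D|\le CL+2\Lambda(H)$, where $\Lambda(X)=\sum_n\log(1+s_n(X))$. In~\eqref{eq:H} choose $R\in[L,L+1]$ satisfying~\eqref{eq:line}. For $p=R+iv$ we have $|e^{-ps}|=e^{-L(R+v)/\sqrt2}$. Considering $v\ge-R$ and $v<-R$ separately, we get
\[
 |\mu(p)e^{-ps}|\le Ce^{-L|R+v|/4}.
\]
The integral in~\eqref{eq:H} therefore has bounded trace norm. The term $j=0$ has $\Lambda\le CL+\log(1/|\theta|)$, because $\real\kappa\ge c|\theta|$. The other terms have $|j|\le CL^2$ and, by~\eqref{eq:E}, $\log|E_j|\le CL/\sqrt{|j|}$. By~\eqref{eq:SS} and Lemma~\ref{lem:sv},
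\[
 \Lambda(H)\le CL^{4/3}+\log(1/|\theta|).
\]
Hence $\J_\ro(\eta L)=O(L^{4/3})$ for every $\ro$. Since $N_\omega(\ro)\log2\le\J_{\ro/2}(\eta L)$, the upper bound is proved.

\subsection{Lower bound}

On the ray $s=\eta L$, the terms of the determinant may cancel. We move $s$ slightly off the ray, to a point where one term dominates, and return by subharmonicity. This use of a complex parameter follows Herman~\cite{He} and Christiansen~\cite{Ch}.

\begin{lemma}\label{lem:off}
Let $m$ be a large integer, $L=m^{3/2}\log^2m$ and $s=\eta L(1+i/m)$. Then $\J_\ro(s)\ge cL\sqrt m$.
\end{lemma}

\begin{proof}
Let $z=\theta-iy$ range over the rectangle $\frac14<\theta<\frac34$, $y_0<y<2y_0$, where $0<y_0\le\frac12$ and $e^{-4\pi y_0}>\ro$. It suffices to find $cL\sqrt m$ zeros of $D$ there. We have $-\frac\pi4<\arg\xi_j<0$ for $j\ge0$, and $\frac\pi2<\arg\xi_j<\frac{3\pi}4$ for $j<0$. With $x_j=\real\xi_j$,
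\begin{equation}\label{eq:Eoff}
 \log|E_j|=L\Bigl(\frac{2\pi y}{x_j}-\frac{x_j}m\Bigr)\quad(j\ge0),\qquad\log|E_j|\le-cL\sqrt{|j|}\quad(j<0).
\end{equation}
In particular, $\log|E_j|\le-L\sqrt j/m$ for $j>m$. Thus $J$ is a Hilbert--Schmidt operator, and by~\eqref{eq:cauchy},
\begin{equation}\label{eq:exp}
 \det(I-\eps H)=\det(I-\eps K)=\sum_S(-\eps)^{|S|}d(S),\qquad d(S)=\prod_{j\in S}E_jA_{jj}\prod_{j,l\in S,\ j<l}q_{jl},
\end{equation}
where $S$ runs over the finite subsets of $\Z$. Here $|A_{jj}|$ is comparable to $1/(1+|j|)$. Let $I_m=\{0,\ldots,m\}$, let $d_n=d(\{0,\ldots,n-1\})$ for $0\le n\le m+1$, and let $d^*=\max_n|d_n|$.

\emph{Subsets of $I_m$.} Suppose that $S\subseteq I_m$, $1\le j\in S$ and $j-1\notin S$, and replace $j$ by $j-1$. Since $x_j-x_{j-1}\ge c/\sqrt m$, we have $|E_{j-1}/E_j|\ge e^{c\log^2m}$. The number $|\xi_j+\xi_l|$ increases with $j\ge0$, its logarithmic derivative being $\real\bigl(2\pi/(\xi_j(\xi_j+\xi_l))\bigr)>0$. By~\eqref{eq:q}, the product of the $|q_{jl}|$ is therefore multiplied by at least
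\[
 \prod_{l=0}^{j-2}\Bigl(\frac{j-1-l}{j-l}\Bigr)^2=j^{-2}.
\]
Each such move thus multiplies $|d(S)|$ by at least $\Gamma=cm^{-2}e^{c\log^2m}$, and $\Gamma\to\infty$. The $n$-element sets at distance $k$ moves from $\{0,\ldots,n-1\}$ correspond to partitions of $k$, so there are at most $2^k$ of them. Hence the sum of $d(S)$ over the $n$-element subsets of $I_m$ is $d_n(1+O(1/\Gamma))$, and $|d(S)|\le d^*$ for all $S\subseteq I_m$.

\emph{Other sets.} We have $|q_{jl}|=1-4\real(\xi_j\bar\xi_l)/|\xi_j+\xi_l|^2$. This is at most $1$ if $j,l\ge0$ or $j,l<0$. In the mixed case $|\real(\xi_j\bar\xi_l)|\le C(|\xi_j/\xi_l|+|\xi_l/\xi_j|)$ and $|\xi_j+\xi_l|\ge c(|\xi_j|+|\xi_l|)$. So always $|q_{jl}|\le1+C/|\xi_j\xi_l|$. As $\sum_{j\in S}1/|\xi_j|\le C\sqrt{|S|}$, it follows that
\[
 |d(S)|\le C^{|S|}\,|d(S\cap I_m)|\prod_{j\in S\setminus I_m}|E_j| .
\]
By~\eqref{eq:Eoff}, $\sum_{j\notin I_m}|E_j|\le e^{-cm\log^2m}$. The sets not contained in $I_m$ therefore contribute at most $C^me^{-cm\log^2m}d^*=o(d^*)$ to~\eqref{eq:exp}.

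\emph{The dominant term.} Let $\tau_n=|d_{n+1}/d_n|$. A single move, together with $|q_{n-1,n}|\le1$, shows that $\tau_{n-1}\ge\Gamma\tau_n$. By~\eqref{eq:q},
\begin{equation}\label{eq:tau}
 \log\tau_n=\log|E_n|+O(m).
\end{equation}
Call $z$ good if no $\tau_n$ lies in $[\frac1{10},10]$. The above estimates give $|\det(I-\eps H)|\le Cm\,d^*$ everywhere, and $|\det(I-\eps H)|\ge d^*/2$ at good points.

Every vertical segment of fixed length contains a good point when $m$ is large. Indeed, the closed sets $\{\frac1{10}\le\tau_n\le10\}$ are disjoint, so a segment without good points would lie in one of them. This contradicts~\eqref{eq:tau}, because
\[
 \partial_y\log|E_n|=\real\frac{2\pi L(1+i/m)}{\xi_n}\ge cm\log^2m .
\]

By~\eqref{eq:tau} and~\eqref{eq:Eoff}, uniformly in the rectangle,
\[
 \log d^*=\sum_{j\ge0}\log_+|E_j|+O(m^2)=\Bigl(\frac{2\sqrt{2\pi}}3\,y^{3/2}+o(1)\Bigr)L\sqrt m .
\]
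The other factors in~\eqref{eq:D} are $e^{O(L)}$. The subharmonic functions $\log|D|/(L\sqrt m)$ are therefore at most $\frac43\sqrt{2\pi}\,y^{3/2}+o(1)$, with equality at the good points, which become dense. By the sub-mean inequality on small discs centred at good points, they converge to $\frac43\sqrt{2\pi}\,y^{3/2}$ in $L^1_{\mathrm{loc}}$. The Laplacian of the limit is positive, so $D$ has at least $cL\sqrt m$ zeros in the rectangle.
\end{proof}

We can now finish the proof of Theorem~\ref{th:count}. Suppose that $N_\omega(\ro)=O(\omega^a)$, where we may assume that $\frac12\le a<\frac23$. The function $\J_\ro$ is subharmonic in $s$, and it is at most $\ro^{-2}$ times the square of the Hilbert--Schmidt norm of $T_s$. Hence $\J_\ro(s)\le C|s|^2$ in the sector $-\frac\pi4\le\arg s\le0$, and $\J_\ro(s)\le Cs$ for $s>0$. On the other side of the sector,
\[
 \J_\ro(\eta L)\le N_\omega(\ro)\log(1/\ro)\le C(1+L^{2a}).
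\]
The sector has opening $\frac\pi4$, so the Phragm\'en--Lindel\"of principle applies to $\J_\ro(s)-C(1+\real s^{2a})$. It gives $\J_\ro(s)\le C(1+|s|^{2a})$ in the whole sector. This contradicts Lemma~\ref{lem:off}, in which $L\sqrt m=L^{4/3}(\log m)^{-2/3}$. \qed

\begin{remark}
The argument gives $N_\omega(\ro)=\omega^{2/3+o(1)}$ only along a sequence of values of $\omega$. We do not know whether $\omega^{-2/3}N_\omega(\ro)$ has a positive limit.
\end{remark}

\appendix

\section{Estimates of $r$}\label{app:r}

\noindent
Here we prove~\eqref{eq:r}. Let $\zeta(\cdot,u)$ be the Hurwitz zeta function, and let $\{u\}$ be the fractional part of $u$. For non-integer $u>0$, formula~\eqref{eq:dchi} and Hurwitz's formula~\cite[25.11.9]{DLMF} give
\begin{equation}\label{eq:dr}
 (\log r)'(u)=\sqrt{\frac2u}\sum_{n\ge1}\frac{\cos(2\pi nu-\frac\pi4)}{\sqrt n}=\frac{\zeta(\frac12,\{u\})}{\sqrt u}.
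\end{equation}
The function $\zeta(\frac12,u)$ is decreasing, and so
\begin{equation}\label{eq:hur}
 \zeta(\tfrac12,u)=u^{-1/2}+\zeta(\tfrac12,1+u)\le u^{-1/2}+\zeta(\tfrac12)\le u^{-1/2}-1.46 .
\end{equation}
Since $r(u)/(8\pi u)=|\nu(\eta\sqrt{4\pi u})|\to1$ as $u\searrow0$, integration of~\eqref{eq:dr} yields the third bound in~\eqref{eq:r}.

Let $Y(u)=\int_0^u\zeta(\frac12,\{v\})\,dv$. On $(0,1]$ we have $Y(u)=2\zeta(-\frac12,u)-2\zeta(-\frac12)$. Thus $Y$ is $1$-periodic, vanishes at the integers, and has mean $-2\zeta(-\frac12)>0.415$. It is non-negative, being concave on $[0,1]$. By~\eqref{eq:hur}, $Y\le\max_u(2\sqrt u-1.46u)<0.685$. Since $r\to1$ at infinity, integration by parts gives
\[
 \log r(u)=\frac{Y(u)}{\sqrt u}-\frac12\int_u^\infty\frac{Y(v)}{v^{3/2}}\,dv .
\]
Hence $r(j)\le1$ for $j=1,2,\ldots$ For $u\ge1$,
\[
 \log r(u)\le\frac{0.685}{\sqrt u}-\frac{0.415}2\sum_{n\ge1}(u+n)^{-3/2}\le\frac{0.685}{\sqrt u}-\frac{0.415}{\sqrt{2u}}<0.4<\log\frac32 .
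\]

\section{Estimates of singular values}\label{app:sv}

\noindent
For a trace class operator $X$ let $\Lambda(X)=\sum_n\log(1+s_n(X))$. Then
\begin{equation}\label{eq:SS}
 \log|\det(I+X)|\le\Lambda(X),\qquad\Lambda(X+X')\le\Lambda(X)+\Lambda(X').
\end{equation}
The first inequality is Weyl's, and the second is proved in~\cite{SS}. The next lemma is used in Sections~\ref{sec:R} and~\ref{sec:count}.

\begin{lemma}\label{lem:sv}
Let $t\ge1$, and suppose that for $1\le|j|\le N$ the numbers $p_j$ and $c_j$ satisfy
\[
 |p_j|\le C_0\sqrt{|j|},\qquad\real p_j\ge\sqrt{|j|}/C_0,\qquad|c_j|\le C_0|j|^{-1/2}e^{t/\sqrt{|j|}} .
\]
Then $\Lambda\bigl(\sum_jc_j\,e_{p_j}\otimes e_{p_j}\bigr)\le C(t^{4/3}+\log N)$, where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
For $m=1,2,4,\ldots$, let $X_m$ be the part of the sum with $m\le|j|<2m$, and let $a=\sqrt m$. The Laguerre functions with Laplace transforms $\sqrt{2a}\,(p-a)^n/(p+a)^{n+1}$, $n\ge0$, form an orthonormal basis of $L^2(0,\infty)$. For the indices in question, $|p_j-a|/|p_j+a|\le e^{-c}$. Hence $\|e_{p_j}\|_2\le Cm^{-1/4}$, and $e_{p_j}$ is within $Cm^{-1/4}e^{-cn}$ of the span of the first $n$ basis functions. It follows that $s_{n+1}(X_m)\le Ce^{t/\sqrt m-cn}$. The rank of $X_m$ is at most $2m$, so
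\[
 \Lambda(X_m)\le C\Bigl(1+\frac t{\sqrt m}\Bigr)\min\Bigl(m,\,1+\frac t{\sqrt m}\Bigr).
\]
This is at most $Ct\sqrt m$ for $m\le t^{2/3}$, and at most $C(1+t^2/m)$ otherwise. Summation over $m\le N$ by means of~\eqref{eq:SS} completes the proof.
\end{proof}

\end{document}
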